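\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\scal}{\mathrm{Scal}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\hS}{\widehat{S}}
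\newcommand{\gtil}{\widetilde{g}}
\newcommand{\Dtil}{\widetilde{\Delta}}
\newcommand{\ntil}{\widetilde{\nabla}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\let\epsilon\varepsilon
\let\phi\varphi

\begin{document}

\title[Stability of the hyperbolic positive mass theorem]
{Stability of the positive mass theorem for asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete asymptotically hyperbolic manifolds of dimension $n\geq3$
with scalar curvature at least $-n(n-1)$ and small mass $m$. We show that one
can remove a compact set with boundary area $O(m^{(n-1)/(n-2)})$ so that the
remainder is almost isometric to hyperbolic space, uniformly out to infinity.
No spin, symmetry or conformal flatness assumption is made. If the metric is
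conformally hyperbolic with constant scalar curvature outside a ball of fixed
radius, we show that the conformal factor differs from one by $O(\sqrt m)$.
Both exponents are optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The mass of an asymptotically hyperbolic manifold was defined by Wang
\cite{Wang} and by Chru\'sciel and Herzlich \cite{CH}. They proved that it is
non-negative for complete spin manifolds with scalar curvature at least
$-n(n-1)$, and zero only for hyperbolic space. The spin assumption was
weakened in \cite{ACG,CD,Sakovich}. It has now been removed in all dimensions
by Hirsch, Khuri, Lesourd and Zhang \cite{HKLZ} and by Tsang \cite{Tsang},
building on work of Brendle and Wang \cite{BW}. Rigidity without spinors is
due to Huang, Jang and Martin \cite{HJM}.

The stability problem asks what small mass says about the geometry. Since a
small neck can hide a large region, some part of the manifold has to be
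discarded. For asymptotically Euclidean manifolds, Lee \cite{Lee} controlled
the conformal factor in a harmonically flat end. Huisken and Ilmanen \cite{HI}
conjectured that in general it suffices to discard a set with small boundary
area. This was proved by Dong and Song \cite{DS} in dimension three, and
recently by G.~Wang and Y.~Zhang \cite{WZ} in all dimensions.

In the hyperbolic setting the first result is that of Dahl, Gicquaud and
Sakovich \cite{DGS}. They consider metrics of the form $U^{4/(n-2)}b$, with
constant scalar curvature, outside a ball of fixed radius. They prove by
compactness that $U\to1$ as the mass tends to zero. Later results assume
spherical symmetry \cite{SS}, a controlled smooth inverse mean curvature flow
\cite{Allen}, or a representation as a graph \cite{CP,CGP}. We know of no
earlier result which is free of such structural assumptions.

In this paper we prove the hyperbolic counterpart of the Huisken--Ilmanen
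conjecture in all dimensions. Theorem \ref{thmA} states that a manifold of
small mass $m$ is almost isometric to $\bH^n$ outside a compact set with
boundary area at most $Cm^{(n-1)/(n-2)}$. This gives measured Gromov--Hausdorff
convergence to $\bH^n$ for arbitrary base points. For the class studied in
\cite{DGS}, Theorem \ref{thmB} replaces convergence by the estimate
$|U-1|\leq C\sqrt m\,e^{-nr}$. Neither exponent can be improved.

The general plan is the one in \cite{WZ}. One deforms the metric so that its
scalar curvature gains the square of a Hessian, and bounds the gain by applying
the positive mass theorem to the deformed metric. One then cuts along a level
set of a defect function, as in \cite{DS}. Three difficulties are particular to
the hyperbolic case.

The first is that the mass is weighted by a lapse function $V$, whose role was
pointed out in \cite{DGS}. We therefore deform the warped product
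$g+V^2dt^2$, in the manner of \cite{FCS,GL}, and prove a positive mass
inequality for pairs $(g,V)$. It has Euclidean relatives in \cite{LLS}, and the
quantity appearing in it is close to the volume-renormalized mass \cite{DKM} of
the warped product.

The second is the choice of $V$. We want to control $\hess V-Vg$, the tensor
used in the static uniqueness argument of \cite{Wang2}. The eigenfunction
$\Delta V=nV$ is not suitable, since $|d\log V|$ can be large near a neck. We
use an equation which is the eigenfunction equation where $|d\log V|$ is
moderate and is of prescribed mean curvature type where it is large.

The third is that the Gram matrix of the natural coordinate functions is not
approximately parallel in a norm which is uniform at infinity. We control it
through an inequality of Hardy type.

We do not treat manifolds with boundary or with several ends, nor intrinsic
flat convergence. The boundary of the discarded set is measured by Hausdorff
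measure and is not made smooth.

The paper is organized as follows. Section \ref{secPrelim} contains the
definitions and the form of the positive mass theorem that we use. Section
\ref{secMain} opens with Theorem \ref{thmA}. Its first subsection derives the
theorem from four intermediate results, and these are proved in the remaining
subsections. Theorem \ref{thmB} is proved in Section \ref{secRate}. Appendix
\ref{secGradient} contains a gradient estimate and Appendix \ref{secDistance} a
lemma on distances in subsets of $\bH^n$.

\section{Preliminaries}\label{secPrelim}

\subsection{The mass of an asymptotically hyperbolic manifold}

Let $n\geq3$, $\kappa=\frac4{n-2}$ and $a=(n-1)\kappa$. The metric of $\bH^n$
is $b=dr^2+\sinh^2r\,g_{S^{n-1}}$. The functions $V_{(0)}=\cosh r$ and
$V_{(i)}=x^i\sinh r$, where $x\in S^{n-1}$, span the space $\cN$ of solutions
of $\hess^bV=Vb$. We write $dv$ for Riemannian volume measure, $\area$ for
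$(n-1)$-dimensional Hausdorff measure, and
\[
S=S^g=\scal^g+n(n-1).
\]

All manifolds are smooth, connected, complete and without boundary. We call
$(M,g)$ \emph{asymptotically hyperbolic} if there is a diffeomorphism $\Phi$
from the complement of a compact set to $\bH^n\setminus\overline B_{R_0}$ with
two properties. The tensor $e=\Phi_*g-b$ is $O(e^{-\tau r})$ in $C^{2,\alpha}$
on unit balls for some $\tau>n/2$, and $S\cosh r$ is integrable. We may assume
that $\tau<n-1$. The compact region bounded by the coordinate sphere $S_R$ is
denoted by $M_R$.

For $V\in\cN$ let
$\mathbb U=V(\divg^be-d\tr^be)+(\tr^be)dV-e(\nabla^bV,\cdot)$. Then
\begin{equation}\label{eqLin}
VS=\divg^b\mathbb U+O(e^{(1-2\tau)r}),
\end{equation}
and the mass functional is $H^g(V)=\lim_{r\to\infty}\int_{S_r}\mathbb
U(\partial_r)$, see \cite{CH}. The mass is
\[
m^g=\frac1{2(n-1)\omega_{n-1}}\inf H^g(V_{(0)}),
\]
where $\omega_{n-1}=\area(S^{n-1})$ and the infimum is taken over the
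compositions of $\Phi$ with isometries of $\bH^n$. A chart attaining it is
\emph{balanced}. If $g=U^\kappa b$ near infinity, then
\begin{equation}\label{eqConfMass}
H^g(V)=a\lim_{r\to\infty}\int_{S_r}\big((U-1)\partial_rV-V\partial_rU\big).
\end{equation}

We use the following case of the positive mass theorem.

\begin{thm}\label{thmPMT}
Let $(M,g)$ be asymptotically hyperbolic with $S\geq0$. Assume that
$e=O(e^{-nr})$ and $S=O(e^{-(n+1)r})$, together with all derivatives. Then
$H^g(V_{(0)})\geq0$.
\end{thm}

This is \cite[Theorem 1.1]{HKLZ} with $k=g$, see also \cite{Tsang}. We only
apply it to metrics on the given manifold $M$. When $M$ is spin the earlier
theorem of \cite{CH} is therefore sufficient.

\subsection{Warped products}

A \emph{pair} $(g,V)$ consists of a metric and a positive function on $M$. We
set
\[
d\mu=V\,dv^g,\qquad \divg_VX=V^{-1}\divg(VX),\qquad
\hS=S-2\Big(\frac{\Delta V}V-n\Big).
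\]
Thus $\hS-n(n+1)$ is the scalar curvature of $g+V^2dt^2$. The pair is
\emph{standard} if it equals $(b,\cosh r)$ outside a compact set, in some chart
at infinity. Its renormalized volume
$\cV=\mu(M_R)-\int_{B_R}\cosh r\,dv^b$ is then independent of large $R$, and
\begin{equation}\label{eqRV}
\int_M(\Delta V-nV)\,dv=-n\cV .
\end{equation}

Let $\sigma_0\in(0,1)$ be a small dimensional constant, to be fixed in the
proof of Proposition \ref{propWeighted}.

\begin{definition}\label{defExcess}
Let $E>0$ and let $Q\geq0$ be a function. A standard pair has \emph{excess $E$
and gain $Q$} if there is a compactly supported function $\sigma$ with
\[
\hS\geq Q+\sigma,\qquad \sup|\sigma|<\sigma_0,\qquad
\int_M\sigma^2d\mu<E,\qquad 2n\cV-\int_M\sigma\,d\mu<E.
\]
\end{definition}

\section{Asymptotically hyperbolic manifolds with small mass}\label{secMain}

In this section we prove our main result. The length metric of $g$ on an open
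set $\Omega$ is denoted by $d_\Omega$.

\begin{maintheorem}\label{thmA}
For $n\geq3$ and $\epsilon\in(0,\frac12]$ there are constants $\delta,C>0$,
depending only on $n$ and $\epsilon$, with the following property. Let
$(M^n,g)$ be asymptotically hyperbolic with $\scal^g\geq-n(n-1)$, and suppose
that $m^g\leq m$ where $0<m\leq\delta$. Then there are a connected open set
$\Omega\subset M$ with compact complement, and an embedding $\Psi$ of a
neighborhood of $\overline\Omega$ into $\bH^n$, such that
\begin{enumerate}[(i)]
\item $(1-\epsilon)g\leq\Psi^*b\leq(1+\epsilon)g$ on $\overline\Omega$;
\item $\area(\partial\Omega)\leq Cm^{\frac{n-1}{n-2}}$ and
$\vol(\bH^n\setminus\Psi(\Omega))\leq Cm^{\frac n{n-2}}$;
\item for all $x,y\in\Omega$,
\[
|d_\Omega(x,y)-d_b(\Psi(x),\Psi(y))|\leq
\epsilon\,d_b(\Psi(x),\Psi(y))+Cm^{\frac1{n-2}}.
\]
\end{enumerate}
\end{maintheorem}

\begin{corollary}
Let $(M_k^n,g_k)$ be asymptotically hyperbolic with $\scal^{g_k}\geq-n(n-1)$
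and $m^{g_k}\to0$. There are connected open sets $\Omega_k\subset M_k$ with
compact complement such that $\area(\partial\Omega_k)\to0$ and such that, for
every choice of $x_k\in\Omega_k$, the spaces
$(\Omega_k,d_{\Omega_k},dv^{g_k},x_k)$ converge to $\bH^n$ in the pointed
measured Gromov--Hausdorff sense.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thmA} with $\epsilon_k\to0$ sufficiently slowly. Compose
$\Psi_k$ with an isometry which takes $\Psi_k(x_k)$ to the origin.
\end{proof}

The power of $m$ in the area bound is the best possible.

\begin{proposition}
There are manifolds as in Theorem \ref{thmA}, of arbitrarily small positive
mass, on which every open set $\Omega$ with compact complement which admits an
embedding satisfying {\rm(i)} has
$\area(\partial\Omega)\geq C_n^{-1}(m^g)^{(n-1)/(n-2)}$.
\end{proposition}

\begin{proof}
Let $L>1$. Let $\beta$ be smooth, non-decreasing, zero near $0$ and constant
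near $\infty$, with $\beta(x)\leq(1-L^{-2})x^{n-2}$ and equality on $[1,2]$.
For $0<\ell<1/L$ consider on $\bR^n$ the metric
\[
g=\frac{d\rho^2}{1+\rho^2-(\ell/\rho)^{n-2}\beta(\rho/\ell)}+\rho^2g_{S^{n-1}}.
\]
It has $S\geq0$ and mass $\frac12\beta(\infty)\ell^{n-2}$, and
$b\leq g\leq L^2b$. The set $N=\{\rho\leq2\ell\}$ has volume at least
$C_n^{-1}L\ell^n$. Put $\sa=\area(\partial\Omega)$. The isoperimetric
inequality of $\bH^n$, applied to $\Psi(N\cap\Omega)$ and to
$M\setminus\Omega$, gives
\[
C_n^{-1}L\ell^n\leq C_n(\ell^{n-1}+\sa)^{\frac n{n-1}}+C_{n,L}\,\sa^{\frac n{n-1}}.
\]
Fixing $L=L(n)$ large, we conclude that $\sa\geq C^{-1}\ell^{n-1}$.
\end{proof}

\subsection{Strategy of the proof of Theorem \ref{thmA}}

Here we state four intermediate results and deduce the theorem from them. The
first turns a gain in scalar curvature into an integral estimate.

\begin{proposition}\label{propWeighted}
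If a standard pair has excess $E$ and gain $Q$, there is a smooth positive
function $\phi$, tending to $1$ at infinity, such that
\[
\int_M\big(Q\phi^2+|d\phi|^2+(\phi-1)^2\big)\,d\mu\leq C_nE.
\]
\end{proposition}

We next describe a deformation which stretches the metric in the radial
direction. Let $w_1=3ne^5$. Fix a smooth function $\vartheta$ on $[0,\infty)$
with $\vartheta=0$ on $[0,3n]$, $\vartheta=1$ on $[w_1,\infty)$ and
$0\leq w\vartheta'\leq\frac14$. Let $h>0$ be small, depending on $n$, and let
$\lambda=\sqrt{1-h^2}$. Define functions of $w\geq0$ by
\begin{equation}\label{eqProfile}
p=2\vartheta+w\vartheta',\qquad W=\sqrt{1+h^2w^2\vartheta},\qquad
s=\frac{hw}W,\qquad c=\sqrt{1-s^2}.
\end{equation}
For small $h$, the function $s$ increases from $0$ to $1$ and $s'>0$. Given a
pair $(g',V)$ we set
\[
v=\log V,\qquad Y=\nabla^{g'}v,\qquad w=|Y|_{g'},\qquad
\cB=\frac{\hess^{g'}V}V-g',
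\]
and we define the \emph{stretched pair} by
\begin{equation}\label{eqStretch}
g_1^{-1}=\lambda^{-2}\big((g')^{-1}-h^2W^{-2}\,Y\otimes Y\big),\qquad V_1=cV.
\end{equation}
To avoid confusion with the volume measure, the differential of $v$ is written
$Y^{\flat'}$. Stretching takes $(b,\cosh r)$ to $(b,\cosh\rho)$, where
$\sinh\rho=\lambda\sinh r$, and takes $d\mu$ to $\lambda^nd\mu$. It therefore
preserves standard pairs and multiplies $\cV$ by $\lambda^n$.

\begin{proposition}\label{propRadial}
Let $(M,g)$ be asymptotically hyperbolic with $S\geq0$, and let
$E>\max\{H^g(V_{(0)}),0\}$. There is a standard pair $(g',V)$ with
$|g'-g|_g\leq h^2$ whose stretched pair has excess $E$ and gain
\[
Q=C_{n,h}^{-1}\big(|\cB|^2\,1_{\{w\leq2w_1\}}+p(w)\big).
\]
\end{proposition}

Angular coordinates come from graphs in $g_1+V_1^2dt^2$. For a function $u$
set
\[
W_u=\sqrt{1+V_1^2|du|^2},\qquad X_u=\frac{V_1\nabla u}{W_u},\qquad
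\cA_u(T)=\nabla_TX_u+\langle X_u,T\rangle\nabla\log V_1,
\]
where everything refers to $g_1$. Then $\cA_u$ is the shape operator of the
graph of $u$. Its norm is taken in the graph metric $g_1+V_1^2du^2$.

\begin{proposition}\label{propAngular}
Let $(g_1,V_1)$ be a standard pair with excess $E$ and gain $Q$, and with
radial coordinate $\rho$. For $i=1,\dots,n$ there is a function $u_i$ with
$|\sinh u_i|\leq1$, and with $\sinh u_i=x^i\tanh\rho$ outside a compact set,
such that
\[
\big(g_1+V_1^2du_i^2,\ \sqrt2\,V_1/W_{u_i}\big)
\]
is a standard pair with excess $2E$ and gain $Q+|\cA_{u_i}|^2$.
\end{proposition}

We apply these two propositions in turn, and let $\phi_i$ be the function
given by Proposition \ref{propWeighted} for the $i$-th of the resulting pairs.
Define
\begin{gather*}
\xi_0=1/V_1,\qquad \xi_i=\sinh u_i,\qquad Z_0=-Y,\qquad Z_i=\sqrt2\,X_{u_i},\\
\Gamma_{\alpha\beta}=g_1(Z_\alpha,Z_\beta)+\xi_\alpha\xi_\beta-\delta_{\alpha\beta},
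\qquad D=\Big(|\Gamma|^2+\sum_i(\phi_i-1)^2\Big)^{1/2},
\end{gather*}
where $0\leq\alpha,\beta\leq n$. Outside a compact set, $\xi$ is the standard
map onto the hemisphere and $Z_\alpha=V_1\nabla\xi_\alpha$, so $\Gamma=0$
there. In particular $D\to0$ at infinity. The definitions also give
\begin{equation}\label{eqdxi}
V_1\,d\xi_i=\Big(\frac{1+\xi_i^2}{2-|Z_i|^2}\Big)^{1/2}Z_i^\flat,\qquad
(1+\xi_i^2)-(2-|Z_i|^2)=\Gamma_{ii}.
\end{equation}

\begin{lemma}\label{lmGram}
There is $\delta_0=\delta_0(n)>0$ such that
\[
\int_{\{D<\delta_0\}}\big(|dD|^2+D^2\big)\,dv^{g_1}\leq C_{n,h}E.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $E=4(n-1)\omega_{n-1}m$. Choose a chart with $H^g(V_{(0)})<E$ and carry
out the constructions above.

\emph{Step 1: the map.} View $\bH^n$ as the hemisphere
$\{x_0>0\}\subset S^n$ with the metric $x_0^{-2}g_{S^n}$. Put
$\xi'=(1/V,\xi_1,\dots,\xi_n)$ and $\Psi=\xi'/|\xi'|$. Then
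$\Psi:M\to\bH^n$ is proper, and near infinity it is a radial diffeomorphism. We
have
\[
\Psi^*b=V^2\Big(\sum_\alpha(d\xi'_\alpha)^2-(d|\xi'|)^2\Big).
\]
Let $\delta_1\leq\delta_0$ be small and work on $\{D<\delta_1\}$. In this step
the implied constants depend only on $n$. Since
$\lambda w\leq|Z_0|_{g_1}$ we have $w\leq2$. Hence $g_1=(1+O(h^2))g$ and
$V_1=(1+O(h^2))V$, and \eqref{eqdxi} gives
\[
V\,d\xi'_\alpha=Z_\alpha^\flat+O(\delta_1+h^2).
\]
The Gram matrix $I-\xi\otimes\xi+\Gamma$ of the $n+1$ vectors $Z_\alpha$ is
singular. Therefore $|\xi|^2=1+O(\delta_1)$, and the other $n$ eigenvalues are
$1+O(\delta_1)$. It follows that
$\sum Z_\alpha^\flat\otimes Z_\alpha^\flat=(1+O(\delta_1))g_1$ and
$|\sum\xi_\alpha Z_\alpha|^2=O(\delta_1)$. Thus
$\Psi^*b=(1+O(\delta_1+h^2))g$. We now fix $\delta_1$ and $h$ so that (i) holds
on $\{D<\delta_1\}$ with $\epsilon/4$ in place of $\epsilon$.

\emph{Step 2: a level set of small area.} For $0<t<\delta_1$ let $\Omega_t$ be
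the unbounded component of $\{D<t\}$, and let $\sa(t)=\area(\partial\Omega_t)$.
Let $N_t(y)$ be the number of preimages of $y\in\bH^n$ in $\Omega_t$. If $t$ is
a regular value of $D$, then $N_t-1$ is integer valued, has compact support,
and has total variation at most $C\sa(t)$. The Sobolev inequality of $\bH^n$
gives $\int|N_t-1|\leq C\sa(t)^{n/(n-1)}$. So for regular values $t<t'$,
\begin{equation}\label{eqIso}
\vol(\Omega_{t'}\setminus\Omega_t)\leq C\int(N_{t'}-N_t)\leq
C\big(\sa(t)+\sa(t')\big)^{\frac n{n-1}}.
\end{equation}
The coarea formula and Lemma \ref{lmGram} give, for all $t<t'$,
\begin{equation}\label{eqCoarea}
\int_t^{t'}\sa\leq C\big(m\vol(\Omega_{t'}\setminus\Omega_t)\big)^{1/2}.
\end{equation}
Put $t_j=\delta_1(1+2^{-j})/8$, $t_j'=\delta_1-t_j$ and
$\sv_j=\vol(\Omega_{t'_j}\setminus\Omega_{t_j})$. The sequence $\sv_j$ is
bounded. By \eqref{eqCoarea} each of the intervals $(t_{j+1},t_j)$ and
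$(t_j',t_{j+1}')$ contains a regular value at which
$\sa\leq C2^j(m\sv_{j+1})^{1/2}$. Then \eqref{eqIso} yields
\[
\sv_j\leq C(4^jm\,\sv_{j+1})^{\frac n{2(n-1)}}.
\]
The exponent is less than one, so iteration gives $\sv_0\leq Cm^{n/(n-2)}$. By
\eqref{eqCoarea} there is a regular value $t$ with
$\sa(t)\leq Cm^{(n-1)/(n-2)}$.

\emph{Step 3: the domain.} The function $N_t$ is locally constant off the
compact immersed hypersurface $\Psi(\partial\Omega_t)$. It therefore equals $1$
on the unbounded component $O_0$ of the complement, and $\Psi|_{\Omega_t}$ has
a smooth inverse over $O_0$. Cover $\Psi(\partial\Omega_t)$ by finitely many
small open balls whose boundaries have total area at most $Cm^{(n-1)/(n-2)}$.
Let $O$ be the unbounded component of the complement of their closures, so that
$\overline O\subset O_0$. Let $O'\subset O$ be given by Lemma \ref{lmDistance}
with $\epsilon/16$ in place of $\epsilon$. For small $\delta$, the set
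$\Omega=\Omega_t\cap\Psi^{-1}(O')$ satisfies (i)--(iii).
\end{proof}

\subsection{Proof of Proposition \ref{propWeighted}}

Let $\cL=-\Delta+n+S/a$. For compactly supported $f$ we have
$\int f^2\Delta V/V\,dv\geq-\int|df|^2dv$. Hence
\[
a\int f\cL f\,dv\geq\int\big((a-2)(|df|^2+nf^2)+\sigma f^2\big)\,dv,
\]
and $\cL$ is coercive on $H^1$. Both $S$ and $\cL V$ have compact support. We
can therefore solve
\[
\cL U=n,\qquad \cL\psi=0,\qquad U-1\in H^1,\quad \psi-V\in H^1.
\]
Near infinity $(\cosh r)^{-n}$ is a supersolution of $\cL$, so $U-1$ and
$\psi-V$ are $O(e^{-nr})$ with all derivatives. Testing the equations with the
negative parts of $U$ and $\psi$, and using the strong maximum principle, shows
that both functions are positive.

The scalar curvature of $U^\kappa g$ is
\[
-n(n-1)\,U^{-\kappa-1}\big(1+(\kappa+1)(U-1)\big).
\]
By Bernoulli's inequality this is at least $-n(n-1)$, and it equals
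$-n(n-1)+O(e^{-2nr})$. Theorem \ref{thmPMT}, formula \eqref{eqConfMass} and
Green's identity give
\begin{equation}\label{eqPsiS}
0\leq H^{U^\kappa g}(V_{(0)})=a\int\psi\,\cL(U-1)\,dv=-\int\psi S\,dv.
\end{equation}

Put $y=\psi/V$, $P=\Delta V/V-n$ and $q=2(n-1)/n$. Since $S=\hS+2P$ and
$1-2/a=1/q$, we have
\[
\Delta y+2\langle d\log V,dy\rangle=\big(\hS/a-P/q\big)y.
\]
Let $F(y)=y^q-1-q(y-1)$. Using $yF'/q-F=(q-1)(y-1)$ we find
\[
\frac{\Delta(VF(y))}V=\frac qa(y^q-y)\hS-(q-1)(y-1)P+F''|dy|^2+nF.
\]
The left-hand side integrates to zero against $d\mu$. We multiply by $a/q$ and
note that $a(q-1)/q=2$. With $\phi=y^{q/2}$, and using \eqref{eqRV} and
\eqref{eqPsiS}, we obtain
\[
\int\Big(\hS\phi^2+\frac{4n}{n-1}|d\phi|^2+\frac{an}qF\Big)d\mu
=\int\psi S\,dv-2\int P\,d\mu\leq2n\cV.
\]
Since $1<q<2$, we have $F\geq C_n^{-1}(\phi-1)^2$. Finally
\[
\hS\phi^2\geq Q\phi^2+\sigma+2\sigma(\phi-1)+\sigma(\phi-1)^2.
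\]
For $\sigma_0$ small the last two terms are absorbed, at the cost of
$C_n\int\sigma^2d\mu$. \qed

\subsection{Proof of Proposition \ref{propRadial}}\label{secRadial}

For a pair $(g,V)$ put $X=hY/W$, so that $|X|=s$, and put $\cH=\divg_VX$.
Define
\[
\cH_0(w)=nh+\frac{(W-1)^2}{hW},\qquad G(w)=\cH_0-sw.
\]
For $w\leq3n$ we have $G=h(n-w^2)$. For $w\geq w_1$ we have $c=1/W$ and
$G=nh-2(1-c)/h$. In between, $G'=-2hw+O(h^3)$, so $G$ is decreasing. Let
$\zeta:\bR\to[0,2]$ be smooth and non-increasing, equal to $2$ on
$(-\infty,v_0-1]$ and to $0$ on $[v_0,\infty)$. The number $v_0$ will be very
negative. The equation for $V$ is
\begin{equation}\label{eqRadial}
\cH=\cH_0(w)-nh\,\zeta(v),\qquad\text{that is,}\qquad
\divg X=G(w)-nh\,\zeta(v).
\end{equation}
Where $w\leq3n$ and $v\geq v_0$ it reads $\Delta V=nV$.

\subsubsection*{The scalar curvature of the stretched pair}

Let $T=\lambda^2\hS(g_1,V_1)$. Suppose first that $w>0$. Let $\nu=Y/w$, and
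denote derivatives along $\nu$ by a dot. Let $A$ be the second fundamental form
of the level sets $\Sigma$ of $v$. For a metric written in terms of these level
sets with lapse $N$, put $k=\dot V/V$ and $\widehat H=\tr A+k$. Then
\begin{align*}
\scal-2\frac{\Delta V}V={}&\scal^\Sigma
-2\Big(\frac{\Delta^\Sigma N}N+\frac{\Delta^\Sigma V}V
+\frac{\langle d^\Sigma N,d^\Sigma V\rangle}{NV}\Big)\\
&-2\nu(\widehat H)-\widehat H^2-|A|^2-k^2 .
\end{align*}
For $(g,V)$ we have $N=1/w$ and $k=w$. Passing to $(\lambda^{-2}g_1,V_1)$
replaces $(N,V,\nu,A,k)$ by $(N/c,cV,c\nu,cA,cw+\dot c)$. We subtract the two
formulas and use $c\dot c=-s\dot s$ and $\cH=\dot s+s\widehat H$. With
$\gamma=\dot s+sw$ and $\varsigma=wss'/c^2$, the result is
\begin{equation}\label{eqT}
\begin{split}
T={}&S+2n-n(n+1)h^2-2\frac{\Delta V}V+s^2|A|^2+\gamma^2+\cH^2+2X(\cH)\\
&+2\varsigma(1-\varsigma)|d^\Sigma\log w|^2 .
\end{split}
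\end{equation}
Since $s\tr A+\gamma=\cH$, we also have
\begin{equation}\label{eqSplit}
s^2|A|^2+\gamma^2=\frac{\cH^2}n+s^2|\mathring A|^2+\frac n{n-1}\beta^2,
\qquad \beta=\gamma-\frac\cH n .
\end{equation}

\begin{lemma}\label{lmPointwise}
Let $h\leq h_0(n)$. Wherever $S\geq0$ and \eqref{eqRadial} holds,
\[
T\geq C_n^{-1}h^2\big(|\cB|^2\,1_{\{w\leq2w_1\}}+p\big).
\]
\end{lemma}

\begin{proof}
In the interior of $\{w=0\}$ we have $T=S+2n-n(n+1)h^2$ and $|\cB|^2=n$. By
continuity we may thus assume that $w>0$. We have
$\Delta V/V=(1-ws'/s)\dot w+W\cH/h$, and $\zeta'\leq0$. Therefore
\begin{equation}\label{eqL}
-2\frac{\Delta V}V+2X(\cH)\geq-\frac{2W\cH}h-L\dot s,\qquad
L=\frac2{s'}\Big(1-\frac{ws'}s-s\cH_0'\Big).
\end{equation}

Suppose that $w\leq2w_1$. We expand in $h$, noting that $\vartheta\leq p/2$:
\begin{gather*}
L=hw^2p\,(1+O(h^2)),\qquad sw-\cH_0/n=h(w^2-1)+O(h^3p),\\
2n-2W\cH_0/h=-nh^2w^2\vartheta-\tfrac12h^2w^4\vartheta^2+O(h^4p).
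\end{gather*}
Also $\cH_0\geq nh$, and the last term of \eqref{eqT} is at least
$h^2|d^\Sigma w|^2$. We insert $\dot s=\beta+\cH/n-sw$ and use
$L\beta\leq\beta^2+L^2/4$. The terms containing $\zeta$ add up to at least
$(2n-Ch^2)\zeta$. Hence
\begin{align*}
T\geq{}&s^2|\mathring A|^2+\frac{\beta^2}{n-1}+h^2|d^\Sigma w|^2+\zeta\\
&+h^2w^4\Big(p-\frac{p+n\vartheta}{w^2}-\frac{\vartheta^2}2-\frac{p^2}4\Big)-Ch^4p.
\end{align*}
We have $\vartheta\leq1$ and $p\leq9/4$, and $w\geq3n$ wherever $p\neq0$. So
the expression in parentheses is at least
$p(1-\frac1{16}-\frac14-\frac9{16})=p/8$. The tangential, mixed and normal
components of $\cB$ are $wA-g|_\Sigma$, $d^\Sigma w$ and $\dot w+w^2-1$. This
gives
\[
|\cB|\leq C\big(|\mathring A|s/h+|\beta|/h+|d^\Sigma w|+p+\zeta\big),
\]
and the estimate follows in this range.

Suppose now that $w\geq w_1$. Then $s'=hc^3$, $\cH_0'=s^3$,
$\varsigma=s^2$ and $L=2sw$. Thus $\gamma^2-L\dot s\geq s^2w^2$, and
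\[
T\geq2n-n(n+1)h^2+s^2w^2+\cH^2-2W\cH/h .
\]
The right-hand side decreases in $\cH$ for $\cH\leq W/h$, and
$\cH\leq\cH_0\leq W/h$. We may therefore replace $\cH$ by
$\cH_0=nh+(W-2+c)/h$. Since $sw=(W-c)/h$, this gives
\[
T\geq\frac{2(1-c)^2}{h^2}-2n(1-c)-nh^2 .
\]
As $1-c\geq2nh^2$ for $w\geq w_1$, we conclude that $T\geq3nh^2$.
\end{proof}

\subsubsection*{Solving the equation}

Let $v_*=\log\cosh r$. For large $R$ we solve \eqref{eqRadial} on $M_R$ with
$v=v_*(R)$ on the boundary. We use the continuity method for
\[
\divg X=t\big(G-nh\zeta\big),\qquad t\in[0,1].
\]
At $t=0$ the solution is constant. The linearization is invertible since
$\zeta'\leq0$. At an interior extremum $G=nh$, so $v_0-1\leq v\leq v_*(R)$. The
large coordinate spheres are strictly mean convex and $G(w)<0$ for large $w$.
Hence $v_*(R)-\Lambda(R-r)$ is a lower barrier on $\{R-1\leq r\leq R\}$ for
large $\Lambda$. This bounds $w$ on the boundary.

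Where $w\geq w_1$, the graph of $u=hv$ in $M\times\bR$ has mean curvature
$H=t(nh(1-\zeta)-2(1-c)/h)$. Let $\widetilde A$ be its second fundamental form
and $\widetilde\nu$ its normal. In the graph metric, the Jacobi equation reads
\[
\Dtil c=-\big(|\widetilde A|^2+\ric(\widetilde\nu,\widetilde\nu)\big)c
-\langle\ntil H,\ntil u\rangle\leq Cc+\frac2h|\ntil c| ,
\]
where we used $\zeta'\leq0$. As $H$ is bounded, Lemma \ref{lmGradient} applies.
It gives a global bound on $w$, and also interior bounds in terms of the local
oscillation of $v$. Standard quasilinear theory \cite{GT} now yields a smooth
solution.

We next compare $v$ with $v_*$, using barriers of the kind introduced for the
Jang equation in \cite{SY}. Suppose that
$|e|+|\nabla e|\leq\Lambda_0e^{-\tau r}$ for $r\geq r_1$. Regard $w$ and $G$ as
functions of $s$. Let $s_\pm(r)$ solve
\[
\frac{ds_\pm}{dr}=G-(n-1)s_\pm\coth r\mp\Lambda_1e^{-\tau r},\qquad
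s_+(r_1)=0,\quad s_-(r_1)=1,
\]
and assume that $\Lambda_1e^{-\tau r_1}<h$. The function $s_*=h\tanh r$ solves
this equation with $\Lambda_1=0$. Since $G=nh$ at $s=0$ and $G=nh-2/h$ at
$s=1$, we get $0<s_+<s_*<s_-<1$ for $r>r_1$. Since $G$ is decreasing and
$\tau<n-1$, we get $|s_\pm-s_*|\leq Ce^{-\tau r}$.

Define $v_\pm$ by $v_\pm'=w(s_\pm)$ and $v_\pm(R)=v_*(R)$, and extend $v_+$ by
a constant to $M_{r_1}$. The derivative $v_-'$ blows up at $r_1$ like
$(r-r_1)^{-1/2}$. Hence $|v_\pm-v_*|\leq Ce^{-\tau r}$ on $[r_1,R]$. The
quantities $w|s''|/s'$, $ws'$, $w|G'|$ and $ds_\pm/dr$ are bounded. So replacing
$b$ by $g$ changes $\divg X-G$, evaluated on $v_\pm$, by at most
$C_1\Lambda_0e^{-\tau r}$. Here $C_1$ depends only on $n$, $h$ and a positive
lower bound for $r_1$. We take $\Lambda_1=2C_1\Lambda_0$, which is allowed once
\begin{equation}\label{eqr1}
2C_1\Lambda_0e^{-\tau r_1}<h .
\end{equation}
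Fix such an $r_1$. For $r>r_1$, the function $v_+$ is a strict supersolution
and $v_-$ a strict subsolution of $\divg X=G$.

Let $v_0<\min v_\pm$. The function $v-v_-$ cannot have a minimum on $S_{r_1}$,
where $v_-$ is vertical, and it cannot have an interior minimum. The function
$v-v_+$ cannot have a positive maximum in $\{r>r_1\}$. Nor can it have one in
$M_{r_1}$, since there we would get $\divg X\leq0<nh$. Thus
\begin{equation}\label{eqDecay}
|v-v_*|\leq Ce^{-\tau r}\qquad\text{for }r_1\leq r\leq R,
\end{equation}
with $C$ independent of $R$ and $v_0$. In particular $\zeta(v)$ is supported in
$M_{r_1}$, and $\int\zeta(v)\,d\mu\leq2e^{v_0}\vol(M_{r_1})$. The interior
gradient bound and Schauder estimates show that \eqref{eqDecay} also holds in
$C^3$ for $r_1+1\leq r\leq R-1$.

\subsubsection*{Cutting off}

On the annulus $\bA=\{R-3\leq r\leq R-2\}$ we interpolate from $(g,v)$ to
$(b,v_*)$ with a cut-off function of $r-R$. This gives a standard pair
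$(g',V)$, and $|g'-g|\leq h^2$ for large $R$. From now on all quantities refer
to this pair.

On $\bA$ we have $w<2$. The function $\theta=\Delta V/V-n$ is $O(e^{-\tau R})$
in $C^1(\bA)$ and vanishes on $\partial\bA$. There $\cH=h(n+\theta)$, so
\eqref{eqT} and \eqref{eqSplit} give $T\geq C^{-1}h^2|\cB|^2+\sigma$ on $\bA$,
with
\[
\sigma=S^{g'}-2\theta+2(n+1)h^2\theta+2h^2Y(\theta).
\]
We put $\sigma=0$ off $\bA$. On $M_{R-3}$ Lemma \ref{lmPointwise} applies, and
outside $M_{R-2}$ both $T$ and $\cB$ vanish. Since $\sigma=O(e^{-\tau R})$ and
$\tau>n/2$, both $\sup|\sigma|$ and $\int\sigma^2d\mu$ tend to zero as
$R\to\infty$. Integrating by parts,
\[
\int\sigma\,d\mu=\int_\bA S^{g'}d\mu-2\lambda^2\int_\bA\theta\,d\mu+o(1).
\]
By \eqref{eqLin} and \eqref{eqDecay}, the first term on the right tends to
$-H^g(V_{(0)})$. The divergence theorem gives $\int_M(\cH-nh)\,d\mu=-nh\cV$. On
$M_{R-3}$ we have $\cH-nh\geq-nh\zeta$, so
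$\int_\bA\theta\,d\mu\leq-n\cV+n\int\zeta\,d\mu$. Altogether
\[
2n\lambda^2\cV-\int\sigma\,d\mu\leq H^g(V_{(0)})+4ne^{v_0}\vol(M_{r_1})+o(1).
\]
For the stretched pair, with error function $\lambda^{-2}\sigma$, the last
quantity in Definition \ref{defExcess} is $\lambda^{n-2}$ times the left-hand
side. It remains to take $-v_0$ and $R$ large. \qed

\subsection{Proof of Proposition \ref{propAngular}}

We drop the index $1$ and write $X=X_u$, $\gtil=g+V^2du^2$, $\eta=V/W_u$ and
$\cH=\tr\cA_u=\divg_VX$. Note that $\eta\,dv^{\gtil}=d\mu$. The function $\eta$
is the normal component of the Killing field $\partial_t$ of $g+V^2dt^2$. With
$\widetilde\nu$ the normal of the graph, it satisfies
\[
\Dtil\eta+\big(|\cA_u|^2+\ric(\widetilde\nu,\widetilde\nu)\big)\eta=-\eta X(\cH).
\]
Together with the Gauss equation this gives the familiar identity
\cite{FCS,GL}
\begin{equation}\label{eqSym}
\hS(\gtil,\eta)=\hS(g,V)+|\cA_u|^2+\cH^2+2X(\cH).
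\end{equation}

Let $\sinh u_*=x^i\tanh\rho$. For large $R$ we solve $\cH=0$ on $M_R$ with
boundary values $u_*$. This is done by the continuity method in the boundary
values. Constants are solutions, so $|\sinh u|\leq1$. The cylinder
$S_R\times\bR$ is strictly mean convex, so the usual barriers
\cite[Chapter 14]{GT} bound the gradient on the boundary. Lemma
\ref{lmGradient} then bounds it everywhere.

Let the pair be equal to $(b,\cosh\rho)$ for $\rho\geq\rho_1$. Over this region
the graph is a minimal hypersurface of $\bH^{n+1}$. The functions
\[
F_0=\cosh\rho\cosh t,\qquad F_1=\cosh\rho\sinh t-x^i\sinh\rho
\]
satisfy $\hess F_j=F_j\,b$ on $\bH^{n+1}$. Hence $\Dtil F_j=nF_j$ on the graph.
Since $|\ntil F_0|\leq F_0$, we have $\Dtil F_0^{-n}\leq nF_0^{-n}$. The
function $F_1$ vanishes at $\rho=R$ and is bounded at $\rho=\rho_1$. By the
maximum principle $|F_1|\leq CF_0^{-n}$, and so
\[
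V|u-u_*|\leq Ce^{-n\rho}
\]
with $C$ independent of $R$. Near a point $x_0$ with
$\rho_1+1\leq\rho\leq R-1$, replace $V$ by $V/V(x_0)$ and $u$ by
$V(x_0)(u-u_*(x_0))$. The equation is unchanged, the warping function is
uniformly smooth, and the solution is uniformly bounded. By Lemma
\ref{lmGradient} and Schauder estimates, $V(u-u_*)=O(e^{-n\rho})$ in $C^3$.

Let $u_i$ interpolate from $u$ to $u_*$ on $\{R-3\leq\rho\leq R-2\}$. For this
function $\cH$ is supported in the annulus and is $O(e^{-nR})$ in $C^1$. The
graph of $u_*$ is the totally geodesic hyperplane $\{F_1=0\}$. On it
$\sqrt2\,\eta=F_0$, the hyperbolic cosine of the distance to the origin. So
$(\gtil,\sqrt2\,\eta)$ is standard, with measure $\sqrt2\,d\mu$ and
renormalized volume $\sqrt2\,\cV$. By \eqref{eqSym} we may take
$\sigma+\cH^2+2X(\cH)$ as its error function. The new terms tend to zero
uniformly and in $L^2(d\mu)$, and
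\[
\int\big(\cH^2+2X(\cH)\big)\,d\mu=-\int\cH^2d\mu\to0.
\]
The proposition follows for large $R$. \qed

\subsection{Proof of Lemma \ref{lmGram}}

Connections and norms refer to $g_1$, and $d\mu=V_1dv^{g_1}$. Constants depend
on $n$ and $h$. We work in $\{w\leq2w_1\}$, where $g_1$ and $g'$ are uniformly
equivalent. Put $\se_0=|\cB|+p$.

\emph{Step 1: structure equations.} We claim that, for unit vectors $T$,
\begin{equation}\label{eqY}
d\log V_1=Y^\flat+O(\se_0),\qquad
\nabla_TY=T-\langle Y,T\rangle Y+O(\se_0).
\end{equation}
By the definition of $\cB$,
$\nabla^{g'}Y^{\flat'}=g'-Y^{\flat'}\otimes Y^{\flat'}+\cB$. Hence
\[
\tfrac12d(w^2)=(1-w^2)Y^{\flat'}+O(|\cB|).
\]
Also $W-1$ and $W'$ are $O(p)$, and $Y^\flat=\lambda^2c^{-2}Y^{\flat'}$.
Differentiating $V_1=cV$, with $c^2=1-h^2w^2/W^2$, gives the first equation. We
also see that $dY^\flat=O(\se_0)$. Finally, by \eqref{eqStretch}, the Lie
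derivative of $g_1^{-1}$ along $Y$ is
\[
-2\lambda^{-2}\big((g')^{-1}-Y\otimes Y\big)+O(\se_0)
=-2\big(g_1^{-1}-Y\otimes Y\big)+O(\se_0).
\]
These two facts give the second equation.

\emph{Step 2: an inequality of Hardy type.} Let $\se\geq\se_0$, and let $Z$ be
a bounded vector field which satisfies, for a constant $z_0$,
\begin{equation}\label{eqZ}
\nabla_TZ=-z_0T-\langle Z,T\rangle Y+O(\se).
\end{equation}
Then $d|Z|^2$ is a multiple of $Z^\flat$ up to $O(\se)$. The field
$J=|Z|^2Y-\langle Z,Y\rangle Z$ is orthogonal to $Z$. From \eqref{eqY} and
\eqref{eqZ} we compute
\[
\divg_{V_1}J=(n-1)\big(|Z|^2+z_0\langle Z,Y\rangle\big)
+|Z|^2|Y|^2-\langle Z,Y\rangle^2+O(\se|Z|).
\]
Let $\chi$ and $f$ be bounded Lipschitz functions, $f$ of compact support.
Assume that on $\{\chi f\neq0\}$ the equations above hold, that $df$ is a
multiple of $Z^\flat$ up to $O(\se)$, and that
$|z_0\langle Z,Y\rangle|\leq|Z|^2/2$. Integrating $\divg_{V_1}(\chi^2f^2J)$ and
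using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eqHardy}
\int\chi^2f^2|Z|^2d\mu\leq C\int_{\{\chi f\neq0\}}\big(\chi^2\se^2+|d\chi|^2\big)d\mu .
\end{equation}

\emph{Step 3: the diagonal terms.} Let
\begin{gather*}
G_i=\{w\leq2w_1,\ \phi_i\geq\tfrac12,\ |Z_i|^2\leq1.9\},\\
\se_i=\se_0+|\cA_{u_i}|+|d\phi_i|+|\phi_i-1|.
\end{gather*}
On $G_i$ we have $W_{u_i}^2\leq20$, so the $i$-th graph metric is uniformly
equivalent to $g_1$. Proposition \ref{propWeighted} therefore gives
$\int_{G_i}\se_i^2d\mu\leq CE$. On $G_i$ the field $Z_i$ satisfies \eqref{eqZ}
with $z_0=0$ and $\se=\se_i$.

Let $\chi_i$ be the product of a cut-off function of $w$, going from $1$ at
$w_1$ to $0$ at $2w_1$, and a cut-off function of $\phi_i$, going from $1$ at
$\frac34$ to $0$ at $\frac12$. Since $p=2$ for $w\geq w_1$, we have
$|d\chi_i|\leq C\se_i$ on $G_i$. Let $f$ be $\Gamma_{ii}$ times a cut-off
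function of $|Z_i|^2$, going from $1$ at $1.8$ to $0$ at $1.9$. By
\eqref{eqdxi}, $d\xi_i$ is a multiple of $Z_i^\flat$. So \eqref{eqHardy}
applies, and
\begin{equation}\label{eqDiag}
\int_{\{|Z_i|^2\leq1.8\}}\chi_i^2\,\Gamma_{ii}^2|Z_i|^2d\mu\leq CE.
\end{equation}

Now multiply each $\chi_i$ by a cut-off function of $|Z_i|^2$, going from $1$
at $1.5$ to $0$ at $1.8$. Let $\chi$ be the product of the resulting $n$
functions, and put $\se=\sum_i(\se_i+|\Gamma_{ii}||Z_i|)$. Where the $i$-th new
cut-off varies we have $\Gamma_{ii}\geq\frac12$. Hence \eqref{eqDiag} yields
\begin{equation}\label{eqChi}
\int\big(\chi^2\se^2+|d\chi|^2\big)d\mu\leq CE .
\end{equation}
On $\{\chi\neq0\}$, equations \eqref{eqdxi} and \eqref{eqY} give
\begin{equation}\label{eqdxi2}
V_1\,d\xi_\alpha=Z_\alpha^\flat+O(\se),\qquad \alpha=0,\dots,n.
\end{equation}

\emph{Step 4: the full matrix.} Let $z\in S^n$ with $0<z_0<1/(100w_1)$, and let
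$Z=\sum z_\alpha Z_\alpha$. This field satisfies \eqref{eqZ} on
$\{\chi\neq0\}$, and
\[
\Gamma(z,z)=|Z|^2+(z\cdot\xi)^2-1.
\]
Let $f$ be the product of $\Gamma(z,z)$ with two cut-off functions. The first is
a compactly supported function of $\Gamma(z,z)$, equal to $1$ on $[-1,1]$. The
second is a function of $|Z|$, going from $1$ at $\frac14$ to $0$ at $\frac18$.
Where $f\neq0$ the number $z\cdot\xi$ is bounded. As $z_0\neq0$ and
$|\xi_i|\leq1$, so is $\xi_0=1/V_1$. By \eqref{eqdxi2} the hypotheses of
\eqref{eqHardy} hold. With \eqref{eqChi} we get
\begin{equation}\label{eqzz}
\int_{\{|Z|\geq1/4,\ |\Gamma|\leq1\}}\chi^2\,\Gamma(z,z)^2d\mu\leq C_zE.
\end{equation}

Let $\delta_0$ be small. On $\{D<\delta_0\}$ we have $\chi=1$. We also have
$|\xi|\leq2$, since $I-\xi\otimes\xi+\Gamma$ is a Gram matrix. In particular
$V_1\geq\frac12$. Moreover $|Z|\geq\frac14$ whenever $|z\cdot\xi|<\frac12$. For
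any vector $\xi$, the $z$ as above with $|z\cdot\xi|<\frac12$ form a non-empty
open subset of $S^n$. A quadratic form is determined by its values at finitely
many points of this set, and the same points work for nearby $\xi$. By
compactness of $\{|\xi|\leq2\}$, finitely many of the estimates \eqref{eqzz}
combine to give
\[
\int_{\{D<\delta_0\}}|\Gamma|^2d\mu\leq CE.
\]
Finally, on $\{D<\delta_0\}$, equations \eqref{eqZ} and \eqref{eqdxi2} give
\[
d\Gamma_{\alpha\beta}=\Gamma_{0\alpha}Z_\beta^\flat+\Gamma_{0\beta}Z_\alpha^\flat+O(\se).
\]
Thus $|dD|+D\leq C(|\Gamma|+\se)$ there, and the lemma follows from
\eqref{eqChi}. \qed

\section{The optimal rate for conformally hyperbolic ends}\label{secRate}

We now return to the class considered in \cite{DGS}.

\begin{definition}
For $R_0>0$, the class $\cA(R_0)$ consists of the asymptotically hyperbolic
manifolds with $\scal^g\geq-n(n-1)$ which have a balanced chart $\Phi$ onto
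$\bH^n\setminus\overline B_{R_0}$ in which $\Phi_*g=U^\kappa b$, $U\to1$ at
infinity, and $\scal^g=-n(n-1)$.
\end{definition}

\begin{maintheorem}\label{thmB}
For $R_1>R_0$ and $k\geq0$ there is a constant $C=C(n,R_0,R_1,k)$ such that
\[
|\nabla^{k}(U-1)|\leq C\sqrt{m^g}\,e^{-nr}
\]
on $\bH^n\setminus B_{R_1}$, for every element of $\cA(R_0)$. For no $R_1>R_0$
does the estimate with $k=0$ remain true if $\sqrt{m^g}$ is replaced by a
function which is $o(\sqrt{m^g})$ as $m^g\to0$.
\end{maintheorem}

We use Lemma 3.2, Proposition 3.4 and the main theorem of \cite{DGS}. They
state that for every $R_1>R_0$ the following hold on $\{r\geq R_1\}$, uniformly
over $\cA(R_0)$.
\begin{enumerate}[(a)]
\item $U$ is bounded above and away from zero, and
$|\nabla^k(U-1)|\leq C_ke^{-nr}$.
\item $|U-1|\leq C_*e^{-nr}\sup_{r\geq R_1}|U-1|$.
\item $\sup_{r\geq R_1}e^{nr}|U-1|\to0$ as $m^g\to0$.
\end{enumerate}
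In \cite{DGS} the positive mass theorem on $M$ is a hypothesis. It is applied
there only to metrics which are conformally hyperbolic with constant scalar
curvature near infinity, so Theorem \ref{thmPMT} covers it.

\begin{proof}[Proof of the estimate]
By (b) and interior estimates for the Yamabe equation, it suffices to prove
$\sup_{r\geq R_1}|U-1|\leq C\sqrt{m^g}$ for every $R_1>R_0$. If $m^g=0$ this
follows from (c). Suppose that it fails along a sequence with masses $m_j>0$.
Then $m_j\to0$ by (a). By (a) and (c), $e^{\tau r}(g_j-b)\to0$ uniformly with
all derivatives outside any ball of radius larger than $R_0$. Fix
$r_1\in(R_0,R_1)$ and $R_2>R_1$ with $C_*e^{-nR_2}\leq\frac12$. Let
$\bA=\{R_1\leq r\leq R_2\}$. We usually omit the index $j$.

We first bound $\cK=\ric+(n-1)g$. Fix $h$, and run the proof of Proposition
\ref{propRadial} with $E=4(n-1)\omega_{n-1}m_j$ and $R\geq j$. For large $j$
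condition \eqref{eqr1} holds, so \eqref{eqDecay} holds with a uniform constant.
By the interior gradient estimate, $V$ is bounded in every $C^k$ and away from
zero on compact subsets of $\{r>r_1\}$, uniformly in $j$. The same is true of
the stretched pair.

Apply Proposition \ref{propWeighted} to the stretched pair. By its proof,
$\phi=(\psi/V_1)^{q/2}$ where $\psi>0$ and $\cL\psi=0$. The Harnack inequality
and Schauder estimates bound $|d\log\phi|$ locally. As
$\int(\phi-1)^2d\mu\leq Cm_j$, it follows that $\phi\to1$ locally uniformly.
The bound on $\int Q\phi^2d\mu$ then shows that $p(w)\to0$ in $L^1_{\rm loc}$.
Since $w$ is uniformly Lipschitz on compact sets, $w\leq2w_1$ there for large
$j$. Consequently $B=\hess V-Vg$ satisfies
\[
\|B\|_{L^2(\bA')}\leq C\sqrt{m_j}
\]
on any compact annulus $\bA'\subset\{r>r_1\}$. We take $\bA'$ to contain $\bA$
in its interior. Any limit of the functions $V$ lies in $\cN$, and so equals
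$\cosh r$ by \eqref{eqDecay}. Thus $|dV|$ is bounded away from zero on $\bA'$
for large $j$.

The metric is conformally flat with scalar curvature $-n(n-1)$. Hence the Ricci
identity reads, up to a sign convention,
\[
\nabla_iB_{jk}-\nabla_jB_{ik}=\frac1{n-2}(\cK\owedge g)_{ijkl}\nabla^lV,
\]
where $\owedge$ is the Kulkarni--Nomizu product. The right-hand side determines
$\cK$: its trace in $i,k$ gives $\cK(\nabla V,\cdot)$, and contraction with
$\nabla^jV$ then gives $\cK$. Therefore
$\|\cK\|_{H^{-1}(\bA')}\leq C\sqrt{m_j}$. The Cotton tensor vanishes, so $\cK$
is a traceless Codazzi tensor. It thus solves a linear elliptic system
$\Delta\cK=\mathrm{Rm}*\cK$ with uniformly smooth coefficients. We conclude
that $|\cK|\leq C\sqrt{m_j}$ on $\bA$.

Write $g=f^{-2}b$ and $u=f-1$. The traceless part of $\hess^bf$ is
$f\cK/(n-2)$, and the Yamabe equation is $2f\Delta^bf=n(f^2+|df|^2-1)$. Hence
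\[
\hess^bu-u\,b=O\big(\sqrt{m_j}+u^2+|du|^2\big)\qquad\text{on }\bA.
\]
Let $y_j=\|u\|_{C^1(\bA)}$, so that $y_j\to0$. By (b) the supremum of $|U-1|$
over $\{r\geq R_1\}$ is attained in $\bA$. Our assumption therefore gives
$y_j/\sqrt{m_j}\to\infty$. So a subsequence of $u/y_j$ converges in $C^1(\bA)$
to a non-zero element $\ell$ of $\cN$. By (b),
$\sup_{S_{R_2}}|\ell|\leq\frac12\sup_\bA|\ell|$. This is impossible, because
$\sup_{S_r}|\ell|$ increases with $r$.
\end{proof}

\begin{proof}[Proof of optimality]
Let $F\neq0$ be a solution of $\Delta^bF=nF$ on $\bH^n$ which is a function of
$r$ times a spherical harmonic of degree two. It is analytic and does not
belong to $\cN$. So $\hess F-Fb$ does not vanish identically on any ball. Let
$k=\chi\,(\hess F-Fb)$, where $\chi\geq0$ is a non-zero radial function with
compact support in $B_{R_0}$. Then $\tr k=0$.

The operator $\Delta^b-n$ is invertible on H\"older spaces with weight
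$e^{-\tau r}$. By the implicit function theorem there are, for small $t$,
functions $U_t=1+t\dot U+O(t^2e^{-\tau r})$ such that $g_t=U_t^\kappa(b+tk)$
has scalar curvature $-n(n-1)$. They satisfy
\[
a(\Delta^b-n)(U_t-1)=t\divg\divg k+O(t^2e^{-2\tau r}).
\]
The metric $g_t$ is invariant under $x\mapsto-x$. So the identity chart is
balanced, and $g_t$ belongs to $\cA(R_0)$. By \eqref{eqConfMass},
\[
H^{g_t}(V_{(0)})=-t\int\langle\hess V_{(0)},k\rangle\,dv^b+O(t^2)=O(t^2).
\]
If $\dot U$ vanished outside $B_{R_1}$, Green's identity would give
\[
0=a\int F(\Delta^b-n)\dot U\,dv^b=\int\chi\,|\hess F-Fb|^2dv^b,
\]
which is false. Hence
$\sup_{r\geq R_1}|U_t-1|\geq C^{-1}|t|\geq C^{-1}\sqrt{m^{g_t}}$.
\end{proof}

\appendix

\section{A gradient estimate}\label{secGradient}

The following is the maximum principle argument of Korevaar \cite{Korevaar}. On
a compact domain $\Omega$ let $N$ be a smooth positive function. Let
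$\gtil=g+N^2du^2$, $W=\sqrt{1+N^2|du|^2}$ and $\eta=N/W$.

\begin{lemma}\label{lmGradient}
Suppose that $u$ has oscillation at most $\Lambda$. Suppose also that wherever
$W\geq\Lambda$,
\[
\Dtil\eta\leq\Lambda(\eta+|\ntil\eta|),\qquad |\Dtil u|\leq\Lambda,\qquad
|\Dtil f|\leq\Lambda\|f\|_{C^2}\quad\text{for all }f\in C^2(\Omega).
\]
Then $W(x_0)$ is bounded, at each interior point $x_0$, in terms of $\Lambda$,
$x_0$ and $(\Omega,g,N)$. Also $\sup_\Omega W$ is bounded in terms of
$\Lambda$, $(\Omega,g,N)$ and $\sup_{\partial\Omega}W$.
\end{lemma}

For a graph in $g+N^2dt^2$ with bounded mean curvature, the last two hypotheses
hold because $u$ and $f$ are restrictions of fixed ambient functions.

\begin{proof}
For the first statement fix $f$ with $f(x_0)=1$ and $f=-1$ on
$\partial\Omega$. For the second take $f=1$. Let
$\psi=f+(u-u(x_0))/(2\Lambda)$, and let $x$ be a maximum point of
$(e^{K\psi}-1)/\eta$, where $K\geq1$. As $\psi(x_0)=1$, it suffices to bound
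$W(x)$. We may assume that $x$ is an interior point and $W(x)\geq\Lambda$. At
$x$ the functions $e^{K\psi}-1$ and $\eta$ have the same logarithmic gradient,
and
\[
\Dtil(e^{K\psi}-1)\leq(e^{K\psi}-1)\frac{\Dtil\eta}\eta
\leq\Lambda e^{K\psi}\big(1+K|\ntil\psi|\big).
\]
Hence $|\ntil\psi|^2\leq C/K$. On the other hand $|\ntil u|\leq1/N$, and
\[
\langle\ntil\psi,\ntil u\rangle\geq\frac{1-W^{-2}}{2\Lambda N^2}-\frac CW .
\]
For large $K$ these inequalities bound $W(x)$.
\end{proof}

\section{Distances in exterior domains}\label{secDistance}

The removal of a set with small boundary may still distort distances. A
Euclidean remedy is given in \cite{DS}. We need the following quantitative
version in $\bH^n$.

\begin{lemma}\label{lmDistance}
For $\epsilon\in(0,\frac14]$ there are $\sa_0,C>0$ with the following property.
Let $O\subset\bH^n$ be open with compact complement, and let
$\area(\partial O)\leq\sa$ where $0<\sa\leq\sa_0$. Then there is a connected
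open set $O'\subset O$ with compact complement such that
\[
\area(\partial O')\leq C\sa,\qquad
\vol(\bH^n\setminus O')\leq C\sa^{\frac n{n-1}},\qquad
d_{O'}\leq(1+4\epsilon)d_b+C\sa^{\frac1{n-1}}.
\]
\end{lemma}

\begin{proof}
Let $\ell=\Lambda\sa^{1/(n-1)}\leq1$, where $\Lambda\geq1$ is chosen below. Put
\[
P(x)=\int_{\partial O\cap B_\ell(x)}d_b(x,y)^{1-n}\,d\area(y).
\]
For $x\in O$, the points of $B_\ell(x)$ which are not joined to $x$ by a
geodesic segment in $O$ have volume at most $C_n\ell^nP(x)$. Call $x\in O$
\emph{good} if $P(x)\leq\theta$. Here $\theta=\theta(n,\epsilon)$ is so small
that this volume is less than $\frac12\vol(B_{\epsilon\ell})$ at good points.

We have $\int P\,dv\leq C\ell\sa$, and the isoperimetric inequality gives
$\vol(\bH^n\setminus O)\leq C\ell\sa$. So the points which are not good have
volume at most $C\ell\sa=C\Lambda^{1-n}\ell^n$. We fix $\Lambda$ so large that
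every ball of radius $\epsilon\ell$ contains a good point.

Two good points at distance at most $\frac32\ell$ are joined by segments in $O$
to a common point within $\epsilon\ell$ of their midpoint. Both segments have
length at most $\ell$. Given any two good points at distance $d$, divide the
geodesic between them into $\lceil d/\ell\rceil$ equal pieces. Replace the
division points by good points within $\epsilon\ell$. We obtain a path in $O$
of length at most $(1+4\epsilon)d+\ell$. It consists of segments of length at
most $\ell$, each of which has a good endpoint.

Let $f$ be the distance within $O$ to the set of good points. By the coarea
formula there is $t\in(\ell,2\ell)$ with $\area\{f=t\}\leq C\sa$. Put
$O'=\{f<t\}$, so that $\partial O'\subset\partial O\cup\{f=t\}$. This set
contains all good points and all the paths just constructed. Each of its points
is joined in $O'$ to a good point by a path shorter than $2\ell$. The three
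estimates follow.
\end{proof}

\end{document}
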